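\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\tM}{\tilde{M}}
\newcommand{\tV}{\tilde{V}}
\DeclareMathOperator{\Isom}{Isom}

\title[Closing of flats without focal points]
{On the closing of flats in manifolds without focal points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a closed manifold without focal points whose metric is real analytic or, more generally, lies in a quasianalytic Denjoy--Carleman class. We prove that if the universal cover of $M$ contains a $k$-flat, then $M$ contains a totally geodesic immersed flat $k$-torus. Consequently $\pi_1(M)$ is word hyperbolic or contains $\Z^2$. This solves the flat closing problem for such metrics; Bangert and Schroeder solved it for analytic metrics of nonpositive curvature. We also prove that the geodesic flow is Anosov as soon as all closed geodesics are hyperbolic, and that this last statement fails in every non-quasianalytic class.
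\end{abstract}

\maketitle

\section{Introduction}

Let $M=\Gamma\backslash\tM$ be a closed connected Riemannian manifold of dimension at least two. It has \emph{no focal points} if the length of every nonzero Jacobi field with $J(0)=0$ is strictly increasing for $t>0$. This holds in nonpositive curvature, but it also allows curvature of both signs \cite{Gu}. A \emph{$k$-flat} is the image of a distance preserving map $\R^k\to\tM$. A flat is \emph{closed} if its stabilizer in $\Gamma$ acts cocompactly on it.

If $M$ has no focal points, every subgroup $\Z^k$ of $\Gamma$ preserves a closed $k$-flat \cite{OS}. The converse question is the flat closing problem, which for nonpositive curvature goes back to Yau's list \cite[Problem 65]{Y}.

\begin{question}\label{closing}
If $\tM$ contains a $k$-flat, does it contain a closed $k$-flat?
\end{question}

In nonpositive curvature the answer is positive for flats of codimension one \cite{Bu,Sc} and, by a theorem of Bangert and Schroeder \cite{BS}, for real analytic metrics. For compact locally CAT(0) spaces a counterexample is given in the recent preprint \cite[Section 7]{Fib}. Without the curvature assumption less is known. Flat strips on higher genus surfaces without focal points are closed \cite{WLW}, and a closed $3$-manifold without focal points also carries a metric of nonpositive curvature \cite{IK}.

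In this paper we answer Question \ref{closing}, in every dimension and codimension, for \emph{quasianalytic} metrics without focal points. By this we mean that $M$ is a real analytic manifold and that the coefficients of the metric lie in a quasianalytic Denjoy--Carleman class $\Q$; see Section \ref{classes}. The analytic functions form the smallest such class.

Let $S_k$ be the bundle of orthonormal $k$-frames of $M$. For a frame $z=(e_1,\dots,e_k)$, lifted to a point $x\in\tM$, put
$$f_z(a)=\exp_x\Big(\sum a_ie_i\Big),\qquad a\in\R^k,$$
and let $\Phi^a(z)$ be the parallel translate of $z$ to $f_z(a)$ along the geodesic $f_z(ta)$. Let $\F_k\subset S_k$ consist of the frames for which $f_z$ preserves distances. On $\F_k$ we have $f_{\Phi^az}(b)=f_z(a+b)$, so $\Phi$ is an action of $\R^k$ there. For $k=1$ it is the geodesic flow on $\F_1=T^1M$. A \emph{zero set} is the set of common zeros of a family of functions of class $\Q$ on $S_k$. Our basic result is the following dichotomy.

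\begin{theorem}\label{dichotomy}
Let $M$ be quasianalytic without focal points, and let $V\subset\F_k$ be a nonempty $\Phi$-invariant zero set, $k\geq1$. Then some frame in $V$ spans a flat which is closed or is contained in a $(k+1)$-flat.
\end{theorem}

Applying it to flats of the largest dimension gives the main theorem.

\begin{theorem}\label{Main}
Let $M$ be quasianalytic without focal points.
\begin{enumerate}
\item If $\tM$ contains a $k$-flat, then it contains a closed $k$-flat, and $M$ contains a totally geodesic immersed flat $k$-torus.
\item Either $\Gamma$ is word hyperbolic or it contains $\Z^2$.
\end{enumerate}
\end{theorem}

Theorem \ref{Main} goes beyond \cite{BS} in two independent ways: positive curvature is allowed, and the metric need not be analytic. It does not answer Question \ref{closing} for arbitrary $C^\infty$ metrics.

The case $k=1$ of Theorem \ref{dichotomy} concerns a second closing problem. The geodesic flow of $M$ fails to be Anosov exactly when some geodesic carries a nonzero parallel perpendicular Jacobi field \cite{E}. Must some \emph{closed} geodesic then carry one? On surfaces this is related to \cite[Question 6.2.1]{BM}; see also \cite{KS}, where the Anosov property is deduced from robust hyperbolicity of closed geodesics. We give an answer with the exact regularity threshold among Denjoy--Carleman classes.

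\begin{theorem}\label{Anosov}
Let $M$ be quasianalytic without focal points. Its geodesic flow is Anosov if and only if every closed geodesic is hyperbolic.
\end{theorem}

\begin{theorem}\label{sharp}
Every non-quasianalytic Denjoy--Carleman class contains a metric of nonpositive curvature on a closed $3$-manifold, all of whose closed geodesics are hyperbolic, but whose geodesic flow is not Anosov.
\end{theorem}

The general scheme, which is to study the $\R^k$-action on framed flats and to close an orbit using hyperbolicity transverse to the flats, is that of \cite{BS}. Two of the tools used there are missing here: the convexity coming from nonpositive curvature, and real analytic geometry. We work on a minimal invariant zero set, where all rank conditions are constant. This spreads information obtained at one point from the multiplicative ergodic theorem over the whole set, and only the monotonicity of stable Jacobi fields is needed. The integration of parallel Jacobi fields to flats follows \cite{BBE}. The control of rotations inside the flats is in the spirit of Eberlein's work on Euclidean factors \cite{E2}.

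Section 2 collects the known results that we use. Section 3 is devoted to Theorem \ref{dichotomy}. The other three theorems are proved in Section 4, which ends with a question.

\section{Preliminaries}

\subsection{Manifolds without focal points}
Let $M$ be closed and without focal points. Then $(x,v)\mapsto(x,\exp_xv)$ is a diffeomorphism $T\tM\to\tM\times\tM$, and all geodesics of $\tM$ are minimizing.

\begin{proposition}\label{nofocal}
Let $J$ be a perpendicular Jacobi field along a geodesic.
\begin{enumerate}
\item If $\liminf_{t\to+\infty}|J(t)|<\infty$, then $|J|$ is nonincreasing on $\R$.
\item If $|J|$ is bounded on $\R$, then $J$ is parallel.
\end{enumerate}
Moreover:
\begin{enumerate}
\setcounter{enumi}{2}
\item Two geodesics of $\tM$ with $\sup_t d(c_1(t),c_2(t))<\infty$ have the same image or bound a totally geodesic flat strip.
\item Every solvable subgroup of $\Gamma$ preserves a flat, possibly a point, and acts cocompactly on it.
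\end{enumerate}
\end{proposition}

For (2) see \cite{E,Es}; statements (3) and (4) are \cite[Theorems 1 and 2]{OS}. For (1), recall that the stable Jacobi field $J^s$ with $J^s(0)=J(0)$ has nonincreasing length on $\R$. The field $J-J^s$ vanishes at $0$, so it is zero or its length tends to infinity \cite[Proposition 2.9]{E}.

\subsection{Quasianalytic classes}\label{classes}
Let $1=m_0\leq m_1\leq\cdots$ be a logarithmically convex sequence with $\sup_{j\geq 1}(m_{j+1}/m_j)^{1/j}<\infty$. Its \emph{Denjoy--Carleman class} $\Q$ consists of the smooth functions which satisfy
$$|\partial^\beta f|\leq AB^{|\beta|}\,|\beta|!\,m_{|\beta|}\qquad\text{for all }\beta$$
on each compact set, for some constants $A,B$. The class contains the analytic functions. It is closed under differentiation, composition, the inverse and implicit function theorems \cite{BiM}, and taking flows of vector fields \cite{Ko}. It is \emph{quasianalytic} if $\sum m_j/((j+1)m_{j+1})=\infty$. By the Denjoy--Carleman theorem this is equivalent to the \emph{identity principle}: a function of class $\Q$ on a connected manifold which vanishes to infinite order at one point is zero.

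From now until Section \ref{example}, $M$ is quasianalytic without focal points. Then the maps $\exp$, $\exp^{-1}$ and $\Phi^a$, and the function $d^2$ on $\tM\times\tM$, are of class $\Q$. In particular $\F_k$ is a zero set, defined by the functions
$$z\mapsto d(f_z(a),f_z(b))^2-|a-b|^2,\qquad a,b\in\R^k.$$
Fix an analytic embedding of $M$ in a Euclidean space \cite{Gr}. It realizes $S_k$ as a compact submanifold of class $\Q$ of another Euclidean space. Projecting the coordinate vector fields, we obtain finitely many vector fields $X_i$ of class $\Q$ which span $TS_k$ at each point.

\subsection{Parallel flats}

\begin{lemma}\label{slab}
Let $h,h':\R^l\to\tM$ preserve distances, with $\sup_a d(h(a),h'(a))<\infty$. Then $w(a)=\exp_{h(a)}^{-1}h'(a)$ is parallel along $h$, and $\Psi(a,s)=\exp_{h(a)}(sw(a))$ satisfies
\begin{equation}\label{e:slab}
d(\Psi(a,s),\Psi(b,t))=|dh_0(b-a)+(t-s)w(0)|
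\end{equation}
for all $a,b\in\R^l$ and $s,t\in\R$. Hence either $w$ is tangent to the image of $h$ and $h'=h(\cdot+b)$ for some $b$, or both images lie in an $(l+1)$-flat.
\end{lemma}

\begin{proof}
Apply Proposition \ref{nofocal}(3) to the images under $h$ and $h'$ of a line in $\R^l$. The segments from $h(a)$ to $h'(a)$, with $a$ on the line, are parallel segments in a flat strip or lie on one geodesic. So $w$ is parallel along every line, and \eqref{e:slab} holds for $s,t\in[0,1]$. The squares of both sides of \eqref{e:slab} are of class $\Q$ in $(a,b,s,t)$, and the identity principle finishes the proof.
\end{proof}

\subsection{Linear cocycles and Lie groups}
We use four standard theorems.

\begin{theorem}[Oseledets; see \cite{BRW}]\label{Oseledets}
Consider a continuous linear action of $\Z^k$ on a vector bundle over a compact metric space, and an ergodic invariant probability measure on the base. There are finitely many linear functionals $\alpha$ on $\R^k$ and an invariant measurable splitting $\bigoplus E_\alpha$ such that, over almost every point,
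$$\log\|a\cdot v\|=\alpha(a)+o(|a|)\qquad\text{for }0\neq v\in E_\alpha,$$
and the angles between the summands decay subexponentially along the orbit.
\end{theorem}

\begin{theorem}[Kesten \cite{Ke}]\label{Kesten}
For a probability preserving transformation and an integrable function, the Birkhoff averages have a positive limit at almost every point where the Birkhoff sums tend to $+\infty$.
\end{theorem}

\begin{theorem}[Sacker--Sell \cite{SS}, Selgrade \cite{Se}]\label{SackerSell}
If a continuous linear flow on a vector bundle over a compact minimal flow has no nonzero bounded orbit, then the bundle is the sum of two continuous invariant subbundles, one uniformly contracted and one uniformly expanded.
\end{theorem}

\begin{theorem}[Auslander; see {\cite[Theorem 8.24]{Ra}}]\label{Auslander}
Let $H$ be a Lie group, $R$ a closed connected solvable normal subgroup, and $D$ a discrete subgroup. Then the closure of the image of $D$ in $H/R$ has solvable identity component.
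\end{theorem}

\section{Main Construction}

In this section we prove Theorem \ref{dichotomy}. By compactness and Zorn's lemma, we may assume that $V$ is minimal among nonempty invariant zero sets. We also assume:
\begin{equation}\label{e:standing}
\text{no flat spanned by a frame of $V$ lies in a $(k+1)$-flat.}
\end{equation}
The flats spanned by $V$ will be shown to form a manifold. We prove that this manifold has dimension zero, which forces the flats to be closed.

\subsection{Minimal zero sets}

\begin{lemma}\label{minimal}
The set $V$ is a compact submanifold of $S_k$. Let $\Omega$ be a family of $1$-forms of class $\Q$ on $S_k$, and let $D_z$ be their common kernel in $T_zV$. If $d\Phi^a(D_z)=D_{\Phi^az}$ for all $a$ and $z\in V$, then $D$ has constant rank and is a smooth subbundle of $TV$.
\end{lemma}

\begin{proof}
For a family of $1$-forms of class $\Q$, let $r(z)$ be the dimension of its span at $z$. The set $\{z\in V:r(z)\leq j\}$ is a zero set, given by the minors of order $j+1$ of the matrices $(\omega_l(X_i))$. So by minimality, $r$ is constant on $V$ whenever it is invariant on $V$.

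Let $I$ be the ideal of all functions of class $\Q$ vanishing on $V$. It is preserved by the diffeomorphisms $\Phi^a$. Hence the family $\{df:f\in I\}$ has constant rank $r$ on $V$. Fix $z\in V$. After relabelling the $X_i$, choose $f_1,\dots,f_r\in I$ with $\det(X_if_l)_{i,l\leq r}\neq0$ at $z$. Near $z$ the equations $f_1=\dots=f_r=0$ define a connected submanifold $N$ of class $\Q$ which contains $V$ locally. Define vector fields $X_j'$ on all of $S_k$ by
$$X_j'f=\det\begin{pmatrix}(X_if_l)_{i,l\leq r}&(X_if)_{i\leq r}\\(X_jf_l)_{l\leq r}&X_jf\end{pmatrix}.$$
They annihilate $f_1,\dots,f_r$ and span $TN$ near $z$. Since the rank is $r$ everywhere on $V$, we have $X_j'I\subset I$. Therefore each $f\in I$ vanishes to infinite order at $z$ along $N$, and so vanishes on $N$. Thus $V=N$ near $z$, and $T_zV=\bigcap_{f\in I}\ker df$.

For the second statement apply the first paragraph to $\Omega\cup\{df:f\in I\}$. A constant rank kernel is locally the kernel of finitely many independent forms, so it is smooth.
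\end{proof}

The group $O(k)$ acts on frames, and $\Phi^a(zA)=(\Phi^{Aa}z)A$. So each $VA$ is again a minimal invariant zero set, and is equal to $V$ or disjoint from it. Let
$$L=\{A\in O(k):VA=V\},\qquad G=\R^k\rtimes L\subset\Isom(\R^k).$$
The group $L$ is compact; we write $L^\circ$ for its identity component and $\mathfrak l$ for its Lie algebra. Let $\tV$ be the preimage of $V$ in the frame bundle of $\tM$. The group $G$ acts freely and properly on $\tV$ by $f_{z\psi}=f_z\circ\psi$, and commutes with $\Gamma$. Two frames of $\tV$ span the same flat exactly when they lie in one $G$-orbit. Hence the flats spanned by $\tV$ form a manifold
$$\W=\tV/G,\qquad m:=\dim\W.$$

Minimality has one more consequence. For $b\in\R^k$, the set of fixed points of $\Phi^b$ in $V$ is an invariant zero set, so it is empty or all of $V$. Thus all points of $V$ have the same group of periods
$$\Pi=\{b\in\R^k:\Phi^b|_V=\mathrm{id}\}.$$
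This group is preserved by $L$. It is discrete, because $M$ has positive injectivity radius.

\subsection{Variations of flats}
Let $\xi\in T_zV$ be tangent to a curve $z_s$ in $V$. The field $Y_\xi=\partial_sf_{z_s}|_{s=0}$ along $f_z$ is a Jacobi field on every line of $\R^k$. Since the flat is totally geodesic, the same holds for its tangential and normal parts. So
$$Y_\xi(a)=df_z\big(\tau(\xi)+\rho(\xi)a\big)+J_\xi(a),$$
where $\tau(\xi)\in\R^k$, $\rho(\xi)\in\mathfrak{so}(k)$, and $J_\xi$ is normal to the flat. Moreover
\begin{equation}\label{e:shift}
J_{d\Phi^a\xi}=J_\xi(a+\cdot\,),\qquad\rho(d\Phi^a\xi)=\rho(\xi).
\end{equation}
The quantities $J_\xi(a)$, $\nabla_uJ_\xi(a)$ and $\rho(\xi)$ are restrictions to $TV$ of vector valued $1$-forms of class $\Q$ on $S_k$. Indeed, they are components of the footpoint velocity of $d\Phi^a\xi$ and of the covariant derivatives of the frame vectors along $d\Phi^a\xi$. So Lemma \ref{minimal} applies to invariant linear conditions on them.

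Given a curve $z_s$ in $\tV$, let $\psi_s\in\Isom(\R^k)$ solve $\partial_s\psi_s=-\tau(\dot z_s)-\rho(\dot z_s)\psi_s$ with $\psi_0=\mathrm{id}$. This removes the tangential part:
\begin{equation}\label{e:normal}
\partial_s(f_{z_s}\circ\psi_s)=J_{\dot z_s}\circ\psi_s.
\end{equation}

\begin{lemma}\label{noparallel}
\begin{enumerate}
\item $J_\xi=0$ if and only if $\xi$ is tangent to a $G$-orbit.
\item If $\nabla J_\xi=0$ on $\R^k$, then $J_\xi=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{minimal} and \eqref{e:shift}, each of the conditions $J_\xi=0$ and $\nabla J_\xi=0$ defines a smooth subbundle of $TV$. So a vector satisfying one of them is the initial velocity of a curve $z_s$ all of whose velocities satisfy it.

In the first case \eqref{e:normal} shows that the flat does not move, so the curve lies in a $G$-orbit. The converse in (1) is clear.

In the second case \eqref{e:normal} shows that $f_{z_s}\circ\psi_s$ is at bounded distance from $f_{z_0}$. If $J_\xi\neq0$, the two flats are distinct for small $s\neq0$. By Lemma \ref{slab} they lie in a $(k+1)$-flat, contrary to \eqref{e:standing}.
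\end{proof}

Thus the spaces $\J_z=\{J_\xi:\xi\in T_zV\}$ form a vector bundle of rank $m$ over $V$, and $\J_z$ is the tangent space of $\W$ at the flat of $z$. We use the norm $\|J\|^2=|J(0)|^2+\sum_i|\nabla_iJ(0)|^2$. The group $\R^k$ acts linearly on $\J$ by $\Phi^aJ=J(a+\cdot\,)$. Since $V$ is compact,
\begin{equation}\label{e:bounded}
\|\Phi^{a+b}J\|\leq C(|b|)\,\|\Phi^aJ\|
\end{equation}
for an increasing function $C$. For $u\in\R^k$ put
$$P_u(z)=\{J\in\J_z:\nabla_uJ=0\text{ on }\R^k\}.$$
By Lemma \ref{minimal}, $\dim P_u(z)$ does not depend on $z$.

\begin{proposition}\label{walls}
Suppose $m>0$. There is a finite nonempty set $\mathcal A$ of nonzero linear functionals on $\R^k$ with the following properties, where $E=\bigcap_{\alpha\in\mathcal A}\ker\alpha$.
\begin{enumerate}
\item $P_u\neq0$ if and only if $\alpha(u)=0$ for some $\alpha\in\mathcal A$.
\item $P_u=\J$ for all $u\in E$.
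\item $\rho(\xi)\in\mathfrak l$ for all $\xi\in TV$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take an ergodic invariant probability measure $\mu$ for the action of $\Z^k$ on $V$, and let $\mathcal A$ be the set of functionals given by Theorem \ref{Oseledets} for $\J$. By \eqref{e:bounded}, the asymptotics in that theorem hold for $a\in\R^k$ as well.

First we show that $0\notin\mathcal A$. Otherwise there is a $\Z^k$-invariant probability measure $\nu$ on the projectivization of $\J$ which projects to $\mu$ and is concentrated on $\mathbb P(E_0)$. To get it, lift $\mu$ by a measurable section of $\mathbb P(E_0)$, average over large cubes and take a limit. The limit is concentrated on $\mathbb P(E_0)$ by Lusin's theorem, since all the averages project to $\mu$. Let $a$ be a coordinate vector of $\R^k$ or its negative. The Birkhoff averages of $\log(\|\Phi^aJ\|/\|J\|)$ under $\Phi^a$ tend to zero $\nu$-almost everywhere. By Theorem \ref{Kesten}, some $J\neq0$ satisfies
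$$\liminf_{j\to+\infty}\|\Phi^{ja}J\|<\infty$$
for all $2k$ choices of $a$. By \eqref{e:bounded} and Proposition \ref{nofocal}(1), $|J|$ is both nonincreasing and nondecreasing on every line parallel to a coordinate axis. So $\nabla J=0$ by Proposition \ref{nofocal}(2), which contradicts Lemma \ref{noparallel}.

Now fix a $\mu$-typical point $z$, and let $J\in E_\alpha(z)$. If $\alpha(u)<0$, then $J$ tends to zero along every line in the direction $u$, so $|J|$ is nonincreasing on these lines. Since $\alpha\neq0$, the same follows by continuity when $\alpha(u)=0$. In that case it applies to both $u$ and $-u$, and so $\nabla_uJ=0$. Hence
$$E_\alpha(z)\subset P_u(z)\qquad\text{whenever }\alpha(u)=0.$$
On the other hand, let $J\in P_u(z)$. Then $\nabla_u\nabla_iJ=R(u,e_i)J$ is bounded along $\R u$, so $\|\Phi^{tu}J\|=O(1+|t|)$. If $\alpha(u)\neq0$ for every $\alpha$, each nonzero element of $\J_z$ grows exponentially as $t\to+\infty$ or as $t\to-\infty$. So $P_u(z)=0$ in that case. This proves (1) and (2) at $z$, and hence everywhere.

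By Lemma \ref{noparallel}(1) and \eqref{e:shift}, $\rho$ induces a bounded linear map $\J\to\mathfrak{so}(k)/\mathfrak l$ which is invariant under $\R^k$. It vanishes on each $E_\alpha(z)$, since this space is contracted in some direction. So (3) holds at $z$, and by Lemma \ref{minimal} it holds everywhere.
\end{proof}

\subsection{The group of rotations}
Hyperbolicity will produce a deck transformation which preserves a flat. It could act on that flat as a screw motion of infinite order, and the next proposition rules this out.

\begin{proposition}\label{finite}
If $m>0$, then $L$ is finite.
\end{proposition}

\begin{proof}
For $A\in L$ we have $\dim P_u(zA)=\dim P_{Au}(z)$. By Proposition \ref{walls}(1), $L$ permutes the hyperplanes $\ker\alpha$. So $L$ preserves $E$, and $L^\circ$ fixes the unit normals of these hyperplanes, which span $E^\perp$. The group $L^\circ$ also fixes the discrete group $\Pi$ pointwise. It therefore suffices to prove
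\begin{equation}\label{e:span}
E\subset\operatorname{span}\Pi.
\end{equation}
We may assume $E\neq0$. Let $\tV_0$ be a connected component of $\tV$, and let $\Gamma_0$ be its stabilizer in $\Gamma$, which acts cocompactly on it. Fix $z_0\in\tV_0$. Let $\mathcal H$ be the set of distance preserving maps $h:E\to\tM$ at bounded distance from $f_{z_0}|_E$, and put $N=\{h(0):h\in\mathcal H\}$.

\emph{Step 1: $N$ is a submanifold on which $E$ acts.}
By Lemma \ref{slab}, any two elements of $\mathcal H$ are at constant distance. So $h$ is determined by $h(0)$, and $N$ is closed. The maps $\Psi(\cdot,s)$ of that lemma belong to $\mathcal H$, so $N$ contains the complete geodesic through any two of its points. By the structure theorem for closed convex sets \cite[Section 1]{CG}, $N$ is a complete totally geodesic submanifold.

For $b\in E$, the vector field $h(0)\mapsto dh_0(b)$ on $N$ is parallel along every geodesic, by \eqref{e:slab}. So it is parallel. The flows $h\mapsto h(\cdot+tb)$ of these fields form a closed subgroup $R\cong E$ of $\Isom(N)$. Their differentials are the parallel translations along their orbits.

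\emph{Step 2: $\Gamma_0$ preserves $N$ and normalizes $R$.}
Join $z_0$ to any $z\in\tV_0$ by a curve $z_s$, and apply \eqref{e:normal}. By Proposition \ref{walls}(3) the linear part of $\psi_s$ lies in $L^\circ$, so it preserves $E$. By Proposition \ref{walls}(2) the right side of \eqref{e:normal} is bounded on $E$. Hence
\begin{equation}\label{e:parallel}
f_z\circ B|_E\in\mathcal H\qquad\text{for some }B\in L^\circ.
\end{equation}
Taking $z=\gamma z_0$ with $\gamma\in\Gamma_0$, we see that $h\mapsto\gamma\circ h\circ B$ is a bijection of $\mathcal H$. This proves the claim.

Let $H$ be the normalizer of $R$ in the Lie group $\Isom(N)$. It contains $\Gamma_0$ as a discrete subgroup. Let $U$ be the closure of the image of $\Gamma_0$ in $H/R$, and let $\Lambda$ be the preimage of $U^\circ$ in $\Gamma_0$. By Theorem \ref{Auslander}, $\Lambda$ is a solvable normal subgroup of $\Gamma_0$. By Proposition \ref{nofocal}(4), it acts on some flat as a Bieberbach group. Its subgroup of translations $\Lambda'$ is characteristic and of finite index, and in particular normal in $\Gamma_0$.

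\emph{Step 3: elements of $\Lambda'$ give periods.}
Let $\gamma\in\Lambda'$. Its conjugates under $\Gamma_0$ lie in the lattice $\Lambda'$ and have the same translation length $\lim_j d(x,\gamma^jx)/j$. So there are finitely many of them. By cocompactness, the displacement of $\gamma$ is bounded on the footpoints of $\tV_0$. Thus for $z\in\tV_0$ the maps $\gamma\circ f_z$ and $f_z$ are at bounded distance. By Lemma \ref{slab} and \eqref{e:standing},
\begin{equation}\label{e:period}
\gamma\circ f_z=f_z(\cdot+b)\qquad\text{for some }b\in\R^k,
\end{equation}
and then $b\in\Pi$.

\emph{Step 4: there are enough periods.}
Let $a\in E$. Consider all full orthonormal frames of $M$ whose first $k$ vectors lie in the image of $\tV_0$. They form a compact set, invariant under parallel translation in the direction $a$. This flow has a recurrent point. So there are $z\in\tV_0$ with footpoint $x$, times $t_j\to\infty$, and $\gamma_j\in\Gamma$ with the following property: $\gamma_j^{-1}f_z(t_ja)\to x$, and parallel translation from $x$ to $f_z(t_ja)$ followed by $d\gamma_j^{-1}$ converges to the identity of $T_x\tM$. In particular $\gamma_j\in\Gamma_0$ for large $j$.

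By \eqref{e:parallel}, the geodesic $f_z(ta)$ is the orbit of $x\in N$ under a one-parameter subgroup $r_t$ of $R$. By Step 1, the differential of $\gamma_j^{-1}r_{t_j}$ at $x$ converges to the identity. Hence $\gamma_j^{-1}r_{t_j}\to\mathrm{id}$ in $\Isom(N)$. Since $U^\circ$ is open in $U$, we get $\gamma_j\in\Lambda$ for large $j$.

Write $\gamma_j=\gamma_j'c_j$ with $\gamma_j'\in\Lambda'$ and $c_j$ in a fixed finite set. Then $d(\gamma_j'x,f_z(t_ja))$ is bounded. By \eqref{e:period} there are $b_j\in\Pi$ with $|b_j-t_ja|$ bounded. So $a=\lim b_j/t_j$ lies in $\operatorname{span}\Pi$, which proves \eqref{e:span}.
\end{proof}

\subsection{Proof of Theorem \ref{dichotomy}}

\begin{proposition}\label{zero}
We have $m=0$.
\end{proposition}

\begin{proof}
Suppose $m>0$, and choose $u$ with $\alpha(u)\neq0$ for all $\alpha\in\mathcal A$. If $\|\Phi^{tu}J\|$ is bounded for $t\in\R$, then by \eqref{e:bounded} the field $J$ is bounded on every line parallel to $u$. So $J\in P_u=0$. Let $Z\subset V$ be a compact minimal set of the flow $\Phi^{tu}$. Theorem \ref{SackerSell} gives a hyperbolic splitting $\J|_Z=\J^s\oplus\J^u$. On $\J|_Z$ we now use the maximum of the norms of the two components. Fix $T>0$ such that $\Phi^{Tu}|_{\J^s}$ and $\Phi^{-Tu}|_{\J^u}$ have norm at most $1/5$.

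Give $V$ a Riemannian metric. For $z\in\tV$, identify $\J_z$ with the orthogonal complement of the $G$-orbit, apply the exponential map of $\tV$, and project to $\W$. By compactness of $V$, this gives charts $\sigma_z$ of $\W$ defined on balls of a uniform radius in $\J_z$, and they are equivariant under $\Gamma$. The transition map from $\sigma_z$ to $\sigma_{\Phi^{Tu}z}$ fixes $0$ and has derivative $\Phi^{Tu}$ there.

Take $z\in\tV$ above a point of $Z$ which is recurrent for $\Phi^{Tu}$. Choose $p\geq1$ and $\gamma\in\Gamma$ with $\gamma z$ very close to $\Phi^{pTu}z$. Define
$$z_j=\Phi^{jTu}z\quad(0\leq j<p),\qquad z_{j+p}=\gamma z_j\quad(j\in\Z).$$
Each $z_{j+1}$ is equal or very close to $\Phi^{Tu}z_j$. By uniform continuity we can first fix a small $r>0$, and then require the return to be so close, that on the ball of radius $r$
$$\sigma_{z_{j+1}}^{-1}\circ\sigma_{z_j}=A_j+\eta_j,\qquad\|\eta_j(0)\|\leq r/8,\qquad\operatorname{Lip}(\eta_j)\leq1/8.$$
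Here $A_j=A_j^s\oplus A_j^u$ is linear, preserves the splitting, and satisfies $\|A_j^s\|\leq1/4$ and $\|(A_j^u)^{-1}\|\leq1/4$.

Let $U_j\subset\W$ be the image under $\sigma_{z_j}$ of the closed ball of radius $r$. Points of $\bigcap_{j\in\Z}U_j$ correspond to sequences $(v_j)$ in these balls with
$$v^s_{j+1}=A^s_jv^s_j+\eta_j^s(v_j),\qquad v^u_j=(A^u_j)^{-1}\big(v^u_{j+1}-\eta_j^u(v_j)\big).$$
The right sides define a contraction, in the supremum norm, from the product of the balls of radius $r$ into the product of the balls of radius $r/2$. Hence $\bigcap U_j$ consists of a single flat $F$, which is interior to each $U_j$. Since $\gamma U_j=U_{j+p}$, we have $\gamma F=F$.

Let $z'\in\tV$ span $F$. Then $\gamma z'=z'\psi$ for some $\psi\in G$. By Proposition \ref{finite}, some power $\psi^q$ with $q\geq1$ is a translation, say by $b$. So $\gamma^qz'=\Phi^bz'$, and $b\in\Pi$. The map $\gamma^{-q}\Phi^b$ of $\tV$ covers the identity of $V$ and fixes $z'$, so it is the identity near $z'$. Therefore $\gamma^q$ fixes every flat $F'\in\W$ close to $F$. Such an $F'$ lies in $U_0,\dots,U_{pq-1}$, and hence in every $U_j$. So $F'=F$. Thus $F$ is isolated in $\W$, contrary to $m>0$.
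\end{proof}

\begin{proof}[Proof of Theorem \ref{dichotomy}]
If \eqref{e:standing} fails, there is nothing to prove. Otherwise $m=0$, so all $G$-orbits in $V$ are open. They are then also closed, hence compact. The orbit of a frame spanning the flat $F$ is the quotient of $zG\subset\tV$ by the stabilizer of $F$ in $\Gamma$. So this stabilizer acts cocompactly on $F$.
\end{proof}

\section{Proofs of Theorems \ref{Main}, \ref{Anosov} and \ref{sharp}}

\subsection{Flats and singular geodesics}

\begin{proof}[Proof of Theorem \ref{Main}]
(1) Let $l\geq k$ be the largest dimension of a flat. Theorem \ref{dichotomy}, applied to $V=\F_l$, gives a closed $l$-flat. By Bieberbach's theorem its stabilizer contains a lattice of translations. A sublattice of rank $k$ preserves a $k$-dimensional affine subspace, and the quotient is the required torus.

(2) If $\tM$ contains a $2$-flat, then $\Gamma$ contains $\Z^2$ by (1). Otherwise Lemma \ref{slab} shows that any two geodesics of $\tM$ at bounded distance have the same image. Two orbits of the geodesic flow which stay close to each other, even after reparametrization, lift to such geodesics, because geodesics of $\tM$ are minimizing. So the geodesic flow is expansive. By Ruggiero's theorem \cite{Ru}, a closed manifold without conjugate points and with expansive geodesic flow has Gromov hyperbolic universal cover.
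\end{proof}

\begin{proof}[Proof of Theorem \ref{Anosov}]
Closed orbits of an Anosov flow are hyperbolic. Conversely, let $V\subset T^1M$ be the invariant set of vectors $v$ whose geodesic $c_v$ carries a nonzero parallel perpendicular Jacobi field. If the flow is not Anosov, then $V\neq\emptyset$ by \cite{E}.

Let $R_t(v)$ be the symmetric operator $R(\cdot,\dot c_v(t))\dot c_v(t)$, moved to $v^\perp$ by parallel translation. Then $v\in V$ exactly when all the $R_t(v)$ have a common nonzero null vector. This is equivalent to
$$\det\sum_{t\in I}R_t(v)^2=0\qquad\text{for every finite set }I\subset\R.$$
So $V$ is a zero set. By Theorem \ref{dichotomy}, either $V$ contains a closed orbit or $\tM$ contains a $2$-flat. In the second case $M$ contains a flat $2$-torus by Theorem \ref{Main}, and the closed geodesics of this torus are tangent to $V$. In both cases some closed geodesic has a nonzero parallel perpendicular Jacobi field. It is not hyperbolic.
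\end{proof}

\subsection{Non-quasianalytic metrics}\label{example}

\begin{proof}[Proof of Theorem \ref{sharp}]
A non-quasianalytic class contains bump functions with arbitrarily small support and with the constant $B$ of Section \ref{classes} equal to $1$; this follows from \cite[Theorem 1.3.5]{H}. Summing such functions with small positive coefficients shows that each closed subset of a compact analytic manifold is the set of zeros of a nonnegative function in the class.

Take a closed hyperbolic $3$-manifold containing an embedded two-sided closed totally geodesic surface $(\Sigma,g_0)$. On a collar $(-2\delta,2\delta)\times\Sigma$, with $\delta<1/2$, the metric is $dr^2+\cosh^2(r)\,g_0$. Let $\mathcal L\subset\Sigma$ be a nonempty geodesic lamination without closed leaves. Choose a function $h\geq0$ in the class which vanishes exactly on $\mathcal L$. Choose also a positive even function $f_0$ in the class with
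$$f_0(r)=\cosh r\ \text{ for }|r|\geq\delta,\qquad f_0''(r)=r^2\ \text{ near }0,\qquad f_0''(r)>0\ \text{ for }r\neq0.$$
Let $\chi$ be an even cutoff function in the class, supported in $(-\delta,\delta)$ and equal to $1$ near $0$. Replace the metric on the collar by
$$dr^2+f^2g_0,\qquad f(r,x)=f_0(r)+\epsilon\,\chi(r)\,r^2h(x).$$

The slices $r=\text{const}$ are umbilic, with principal curvature $\lambda=f_r/f$. Let $e_0=\partial_r,e_1,e_2$ be an orthonormal frame. By the Riccati, Codazzi and Gauss equations, the negative of the curvature operator in the basis $e_0\wedge e_1$, $e_0\wedge e_2$, $e_1\wedge e_2$ is
$$\begin{pmatrix}A&0&p_1\\0&A&p_2\\p_1&p_2&C\end{pmatrix},\qquad A=\frac{f_{rr}}{f},\qquad C=\lambda^2+\frac{1+\Delta_{g_0}\log f}{f^2},$$
where $p_1^2+p_2^2$ is the squared norm of the gradient of $\lambda$ along the slice. For small $\epsilon$ we have $C\geq c$ and $A\geq cr^2$, with $c>0$ independent of $\epsilon$, while $p_1^2+p_2^2=O(\epsilon^2r^2)$. Moreover $A$ vanishes exactly on $\{0\}\times\mathcal L$. So for small $\epsilon$ the curvature is negative off $\{0\}\times\mathcal L$. On that set it is nonpositive and $R(\partial_r,v)v=0$ for $v$ tangent to $\Sigma$.

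The surface $\{0\}\times\Sigma$ is totally geodesic, with metric a constant multiple of $g_0$. Along a leaf of $\mathcal L$ the field $\partial_r$ is a parallel Jacobi field, so the flow is not Anosov. A closed geodesic which is not hyperbolic has a nonzero bounded, hence parallel, perpendicular Jacobi field. It must then lie in $\{0\}\times\mathcal L$, and so be a leaf of $\mathcal L$. But $\mathcal L$ has no closed leaves.
\end{proof}

The absence of focal points enters Section 3 through Proposition \ref{nofocal} and the fact that geodesics of $\tM$ minimize. Lemma \ref{minimal} does not use it. If we only assume that there are no conjugate points, a bounded Jacobi field need not be parallel, and boundedness is no longer a condition to which that lemma applies.

\begin{question}
Let $M$ be a closed real analytic manifold without conjugate points whose universal cover contains a $2$-flat. Does $\pi_1(M)$ contain $\Z^2$?
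\end{question}

\end{document}
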